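\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\bB}{\mathbf B}
\newcommand{\bK}{\mathbf K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\bq}{\mathbf q}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Renormalization of multicritical circle maps]{Renormalization of multicritical circle maps: the full horseshoe and its analytic invariant manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

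\begin{abstract}
We consider analytic circle homeomorphisms with $N$ critical points of arbitrary odd orders and arbitrary irrational rotation number. Their renormalizations converge to a uniformly hyperbolic horseshoe, whose stable and unstable manifolds are analytic and of uniform size. As a consequence, the topological class of every such map is a real-analytic submanifold of codimension $N$.
\end{abstract}
\maketitle

\section{Introduction}
We construct a renormalization horseshoe for analytic circle maps with $N$ critical points of any odd orders, with no restriction on the irrational rotation number. It is a uniformly hyperbolic attractor with $N$ unstable directions (Theorem~\ref{A}). Its stable and unstable manifolds are analytic, with a radius of analyticity independent of the combinatorics (Theorem~\ref{B}). It follows that all topological classes are real-analytic submanifolds of codimension $N$, including those with Liouville rotation numbers (Theorem~\ref{C}).

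For one critical point, hyperbolicity is due to Yampolsky \cite{Ya1,Ya2}, after the work of de~Faria and de~Melo \cite{dFdM}. For two cubic critical points, Yampolsky \cite{Ya3} treated periodic combinatorics. Estevez and Yampolsky \cite{EY} extended this to bounded type, using the complex bounds of \cite{ESY}; see \cite{GY} for rigidity. For unbounded type, up to $N$ almost parabolic cycles appear at each level, and the derivative of renormalization is unbounded. The stable manifold theorem then does not apply, even when linear hyperbolicity is known. In \S\ref{sec:mfld} we show that the \emph{graph} of the operator is uniformly analytic, and this is enough.

We do not use complex {\it a priori} bounds. The main estimate (\S\ref{sec:apriori}) rests on the fact that $z\mapsto z^d$ preserves the measure $dx\,dy/y^2$ when $d$ is odd. Pulling back the harmonic extension of a conjugacy therefore changes its energy by a bounded amount, and convexity of energy makes the conjugacy almost affine at most scales. The argument is in the spirit of Thurston's pull-back and McMullen's inflexibility \cite{McM}. The energy we use also appears in \cite{DMM}. Factoring a map into unicritical pieces is an idea from \cite{Ya3,EY}. Uniformizing a thin glued annulus follows \cite{GoY}, and Fatou coordinates were applied to unbounded type in \cite{Ya2}. Non-integer exponents are not covered.

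\section{Preliminaries}

\subsection{Multicritical circle maps and chains}
Fix odd integers $d_1,\dots,d_N\ge3$. A \emph{multicritical circle map} is an orientation preserving analytic homeomorphism of $\TT=\RR/\ZZ$ with $N$ critical points of these orders. If its rotation number is irrational, it is conjugate to a rotation \cite{Yoc}. Its \emph{signature} consists of the rotation number, the orders, and the relative positions of the critical points in the rotation coordinate. Thus a signature is a topological class of maps with marked critical points.

A \emph{chain} is an $N$-tuple $F=(F_1,\dots,F_N)$ of orientation preserving analytic homeomorphisms of $\TT$, each with $0$ as its only critical point, the orders being a permutation of the $d_i$. We view it as the map $(i,x)\mapsto(i+1,F_i(x))$ of $\ZZ/N\times\TT$, and we suppress the index. So $|x|$ is the distance from $x$ to the critical point of its own circle.

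The chain is \emph{irrational} if the rotation number $\rho$ of $F^N$ is. It is then conjugate, by a unique map fixing the critical points, to a chain of rotations by angles $\tau_i$ with $\sum\tau_i=\rho$. These angles, with the list of orders, form the signature $\sigma(F)$. It is continuous on irrational chains. Distances in the rotation coordinate will be called \emph{angular}.

Let $\bB_r$ be the complex Banach manifold of $N$-tuples of degree one maps to $\CC/\ZZ$, holomorphic in $|\Im z|<r$ and continuous up to the boundary, whose derivatives at $0$ vanish to the prescribed orders. It is locally affine, and we use the uniform norm. Let $\bK(r,C)\subset\bB_r$ consist of the chains with
$$|F_i(z)-F_i(0)-z|\le C\ \text{ in the strip},\qquad F_i'(x)\ge C^{-1}|\sin\pi x|^{d-1}\ \text{ on }\RR,$$
where $d$ is the order of $F_i$. We write $\|\cdot\|_*$ for the $C^k$ norm on the real line, $k=7+\max d_i$.

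\begin{lem}\label{model}
Every irrational signature is realized by a chain $F_i=P_i+t_i$, where $P_i(0)=0$ and $P_i'$ is proportional to $\sin^{d_i-1}\pi x$.
\end{lem}
\begin{proof}
First let all $\tau_i\in q^{-1}\ZZ$. The tuples of nondecreasing degree one maps $h_i:q^{-1}\ZZ\to\RR$ with $h_i(0)=0$ form a compact convex set. The transformation $h_i(\theta)\mapsto P_i^{-1}(h_{i+1}(\theta+\tau_i)-h_{i+1}(\tau_i))$ has a fixed point in it. Put $t_i=h_{i+1}(\tau_i)$. Approximating the given angles by rational ones, we get monotone limits with $h_{i+1}(\theta+\tau_i)=F_i(h_i(\theta))$ off a countable set. So $F^N$ has rotation number $\rho$. It is minimal, hence the $h_i$ are homeomorphisms, and they fix $0$.
\end{proof}

\subsection{Real {\it a priori} bounds}
Let $p_n/q_n$ be the convergents of $\rho$, and $\eps_n=|q_n\rho-p_n|$. The \emph{level $n$ interval} at $x$ joins $x$ to $F^{Nq_n}(x)$; let $\ell_n(x)$ be its length. Constants in $\lesssim$ and $\asymp$ never depend on the rotation number or on the level. A constant is \emph{beau} if, for levels $n\ge n_0(r,C)$, it does not depend on $r$ and $C$.

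\begin{thm}\label{real}
For irrational $F\in\bK(r,C)$ the following hold with beau constants, where $\lambda<1$ and $A$ is any fixed number.
\begin{enumerate}
\item[(B1)] Intersecting intervals of the same level are comparable. Also $\ell_{n+k}(x)\lesssim\lambda^k\ell_n(x)$ and $\ell_{n+1}(0)\asymp\ell_n(0)$.
\item[(B2)] For $k\le Aq_{n+1}$ we have $DF^k(x)\lesssim\ell_n(F^kx)/\ell_n(x)$. The reverse inequality holds if $|F^jx|\ge\ell_n(F^jx)/A$ for all $j<k$.
\item[(B3)] For $k\le Aq_{n+1}$ and fixed $s>1$, $\sum_{j<k}\min(1,\ell_n(F^jx)/|F^jx|)^s\lesssim1$.
\item[(B4)] Let $n\ge n_0$ and $\gamma=F^{Nq_{n+1}}$. Let $D_n(x)$ be the number of $\gamma$-steps from $x$ to the nearest critical point of $\gamma$. Then $\ell_{n+1}(x)/\ell_n(x)\asymp(1+D_n(x))^{-2}$. If this ratio is small, then on a neighborhood of $x$ of size $\asymp\ell_n(x)$ the map $\gamma$ is a diffeomorphism with $|\gamma''|\asymp\ell_n(x)^{-1}$ and $|\gamma'''|\lesssim\ell_n(x)^{-2}$.
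\end{enumerate}
\end{thm}
Items (B1) and (B2) are the real and $C^1$ bounds of \cite[\S3]{EdF} and \cite[\S\S2--3]{EdFG}. Item (B4) combines the estimate $S\gamma\lesssim-\ell_n^{-2}$ of \cite[\S4]{EdFG} with the critical spot estimate and Yoccoz's lemma \cite[\S4]{EdF}. (If $\gamma-\id$ and $\gamma''$ were both small, then $\gamma'''<0$ would force a fixed point.) These papers deal with a single circle map. Their proofs use the cross-ratio inequality, the Koebe principle and the power law, one step of an orbit at a time. They therefore apply to chains, uniformly on $\bK(r,C)$.

By (B1), $\ell_n(x')\lesssim\ell_n(x)+|x-x'|$. This gives (B3): the intervals in question have bounded overlap, and those at distance $\asymp\ell_m(0)$ from $0$ have length $\lesssim\lambda^{n-m}\ell_m(0)$.

\subsection{Towers and branches}
Let $F$ be irrational, $n$ even, and $c$ a critical point. Put $a=Nq_n$ and $b=Nq_{n-1}$. The \emph{base orbit} is $x_t=F^{t-a-b}(c)$, $0\le t\le a+b$; assume that only its last point is critical. Let $I=[x_b,x_0]\ni c$ and $I'=[x_0,x_a]$. The \emph{atoms} $F^tI$ $(t<a)$ and $F^sI'$ $(s<b)$ form two towers which tile the circles. The \emph{branch} $w$, of \emph{level} $n$, records $q_{n-1}$, $q_n$, the choice of $c$, and the atom containing each critical point.

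Glue $F^tI$ to $F^sI'$ at both ends by iterates of $F$ along the base orbit. This gives an analytic circle $M(t,s)$, and $M(a,b)=M(0,0)$. Increase $t$ from $0$ to $a$, and then $s$ from $0$ to $b$. At each step $F$ induces a map to the next circle, and exactly $N$ of these steps are critical. Let $M_1=M(0,0),M_2,\dots,M_N$ be the circles just before the critical steps. The maps $M_j\to M_{j+1}$ form the \emph{induced chain}. Its signature $S_w(\sigma(F))$ is read off from $\eps_{n-1}$, $\eps_n$ and the positions of the critical points in their atoms. Conversely, these data and $w$ determine $\sigma(F)$. So $S_w$ is a homeomorphism between open sets of irrational signatures.

The same construction, with times not multiplied by $N$, turns a multicritical circle map into a chain as soon as the atoms are short.

A branch is \emph{admissible} if the points $x_t$, $t<a+b$, are at angular distance greater than $\eps_{n+m}$ from the critical points. It is \emph{weakly admissible} if this holds with $\eps_{n+m}/2$. The constant $m=m(N)$ is fixed in the next lemma.

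\begin{lem}\label{comb}
{\rm(a)} An admissible branch exists at every even level.

{\rm(b)} A branch of level $n$, followed by a branch $w'$ of level $n'$ of the induced chain, is a branch of level $n+n'$. The latter is admissible if and only if $w'$ is.

{\rm(c)} Let $L$ be large and even. Every signature induced by an admissible branch has an infinite past under admissible branches of level $L$.
\end{lem}
\begin{proof}
(a) Otherwise the backward orbit of each critical point comes $\eps_{n+m}$-close to a critical point within time $a+b$. Following a cycle, we find $0<q\le2Nq_n$ with $\dist(q\rho,\ZZ)\le N\eps_{n+m}$. This is false for large $m$.

(b) The induced chain is a first return map, with closest returns at angular distances proportional to $\eps_n,\eps_{n+1},\dots$. So both constructions give the first return to the same interval. They meet the critical points in the same order and at the same distances.

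(c) Take a chain of rotations whose towers of level $2L$ have the required ratio of widths. Mark the $j$-th critical point at the required position on floor $j-1$ of the required tower. This branch induces the given signature, and it is admissible. By (a) and (b) it factors into two admissible branches of level $L$. So the signature has a predecessor which is itself induced, and we repeat.
\end{proof}

\subsection{Renormalization theorems}
In \S\ref{sec:op} we choose coordinates on the $M_j$, which turn the induced chain into a chain $\cR_wF$. The operator $\cR$ is the collection of the $\cR_w$ of a fixed level $L$. An \emph{orbit} is a sequence of irrational chains $f_k\in\bK$ with admissible branches $w_k$ such that $f_{k+1}=\cR_{w_k}f_k$. It is \emph{complete} if $k\in\ZZ$. Orbits of signatures are defined in the same way, and $D\cR$ denotes the derivative of the branch in use.

\begin{thm}\label{A}
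There are $\bB=\bB_r$, $\bK=\bK(r,C)$ and $L$ with the following properties.
\begin{enumerate}
\item Let $w$ be admissible of level $L$ for an irrational $f\in\bK$. Then $\cR_w$ is a compact holomorphic operator near $f$ in $\bB$, and $\cR_wf\in\bK$. Every multicritical circle map with irrational rotation number has a renormalization in $\bK$.
\item Each complete orbit of signatures is realized by exactly one complete orbit. For each orbit $(g_k)_{k\ge0}$ there is a complete orbit $(f_k)$, with the same signatures for $k\ge1$, such that $\|g_k-f_k\|\lesssim2^{-k}$.
\item Along each complete orbit the tangent space has an invariant splitting $E^s\oplus E^u$, with $\dim E^u=N$ and uniformly bounded projections. Moreover $\|D\cR v\|\le\frac12\|v\|$ on $E^s$ and $\|D\cR v\|\ge2\|v\|$ on $E^u$.
\end{enumerate}
\end{thm}

\begin{thm}\label{B}
There is $\varrho>0$ such that every complete orbit has local stable and unstable manifolds $W^s(f_0)$ and $W^u(f_0)$ which are graphs over the $\varrho$-balls of $E^s$ and $E^u$. The graph maps extend holomorphically to the complex $\varrho$-balls, with a uniform bound. The chains in $W^s(f_0)$ have the signature of $f_0$.
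\end{thm}

\begin{thm}\label{C}
Let $f$ be a multicritical circle map with any irrational rotation number. Consider the Banach manifold of such maps, with the same critical orders, analytic in a fixed strip. Near $f$, the maps with the signature of $f$ form a real-analytic submanifold of codimension $N$. The same holds for chains.
\end{thm}

Taking $N=2$, $d_1=d_2=3$ and a periodic orbit gives the conclusions of \cite{Ya3}, for our version of the operator.

\section{Cylinder renormalization of chains}\label{sec:op}

\subsection{The operator}
A branch of level $n$ has \emph{margin} $\eta$ if $|x_t|\ge\eta\ell_n(0)$ for $t<a+b$. By (B1), weakly admissible branches have a beau margin $\eta_1$. We will also need smaller margins, and constants may depend on the margin.

\begin{lem}\label{koebe}
Let $k\le2Nq_n$ and $|F^jx|\ge\eta\ell_n(0)$ for $j<k$. Then $F^k$ is univalent, with distortion at most $2$, on a disc of radius $c\,\ell_{n-1}(x)$ about $x$. The constant $c=c(\eta)$ is beau.
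\end{lem}
\begin{proof}
By (B2), the distortion is bounded on a real interval of radius $\asymp\ell_{n-1}(x)$. Near the real axis $|SF(z)|\le d^2|z|^{-2}+O(1)$. If the claim holds for all shorter iterates, the chain rule and (B3) give $|SF^k|\lesssim\ell_{n-1}(x)^{-2}$ on the disc. Together with the real bound, this proves the claim for small $c$.
\end{proof}

Rescale the two intervals forming each $M_j$ to unit length. These intervals lie within $O(\ell_n(0))$ of critical points. The \emph{data} of $F$ are the rescaled gluing germs and the rescaled iterates which make up the maps $M_j\to M_{j+1}$. Each consists of iterates as in Lemma~\ref{koebe} and at most one critical step. So the data are holomorphic and bounded on complex neighborhoods of some beau size $3c'$. We measure distances between data on the $c'$-neighborhoods.

Place the two intervals side by side in $\RR/2\ZZ$. Near each junction, interpolate between the identity and the gluing germ by a fixed cutoff which varies slowly on the logarithmic scale. This maps a thin annulus diffeomorphically onto a complexification of $M_j$. The Beltrami coefficient of this map is small and holomorphic in the data. Extend it by zero and solve the Beltrami equation on the cylinder. We obtain a conformal coordinate $\pi_j$ near $M_j$ with values in $\CC/\ZZ$, which we normalize to vanish at the critical point. It is holomorphic in the data, and real for real data. Let $\cR_wF$ be the induced chain in these coordinates. It is a Lipschitz function of the data.

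For the margin $\eta_1$ we get $\cR_wF\in\bK(2r,C/2)$ with beau $r$ and $C$. Enlarge $C$ so that $\bK=\bK(r,C)$ contains the chains of Lemma~\ref{model}. Any even $L\ge n_0(r,C)$ now satisfies Theorem~\ref{A}(1). We fix $L$ in \S\ref{sec:conv}; until then no constant depends on it.

By Lemma~\ref{comb}(b), an iterate of $\cR$ is the chain induced by a single branch, written in other coordinates. These coordinates also have bounded derivatives after rescaling, since their successive factors act on exponentially shrinking intervals.

\subsection{Links}
We compare chains by smooth approximate conjugacies. A \emph{source} for $G$ of \emph{scale} $s$ is a $C^\infty$ diffeomorphism supported in $[G(0)-s,G(0)+s]$. Its \emph{size} is the $C^6$ distance of it and its inverse from the identity, after this interval is rescaled to $[-1,1]$. It has \emph{level $n$} if $s$ is comparable to the length of a level $n$ atom containing $G(0)$. It is \emph{deep} if $s$ is below a suitable small constant.

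A \emph{link} from $F$ to $G$ is a pair $(h,\psi)$ such that
$$h\circ F=\psi\circ G\circ h.$$
Here $h$ is a $C^\infty$ diffeomorphism fixing the critical points. On each circle $\psi$ is a product of at most three sources of bounded size, the finer ones being applied first. Let $\delta$ be the sum of their sizes, and put
$$Q(h)=\sup_{x\in\RR,\,y>0}\Big|\log\frac{h(x+y)-h(x)}{h(x)-h(x-y)}\Big|,\qquad e=Q(h)+\delta+\|F-G\|.$$

Suppose the sources are much finer than the atoms of a branch. Then a link from $F$ to $G$, read in the coordinates $\pi_j$, is a link between the renormalizations. The next lemma goes in the other direction.

\begin{lem}\label{surgery}
Let $F$ be irrational, and let $F$ and $G$ have a common branch of level $n$, with renormalizations $f$ and $g$. Let $(h_1,\psi_1)$ be a link from $f$ to a chain $g'$, with at most two sources on each circle, all deep. Assume that $\|g-g'\|_*$ is small, or that $g'=f$ and $h_1=\id$.

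Then there is a link $(h,\psi)$ from $F$ to $G$ which matches the base orbits. Its sources are those of $\psi_1$, read in coordinates, and one more on each circle, of level $n$ and size $\lesssim\|g-g'\|_*$. They avoid the points $x_1,\dots,x_{a+b}$ for $G$. On each atom, $h$ is $\varphi\circ h_1$ read in coordinates, where $\|\varphi^{\pm1}-\id\|_{C^6}\lesssim\|g-g'\|_*$.
\end{lem}
\begin{proof}
The two junctions of each $M_j(G)$ are backward $g$-iterates of the first critical point. They cut $M_j(G)$ into two arcs, one for each tower. Mark the corresponding points for $g'$.

We build diffeomorphisms $\varphi_j$ from the circles of $g'$ to those of $g$. Near $0$ put $\varphi_j=g_j^{-1}\circ T_j\circ g_j'$, where $T_j$ is the translation taking $g_j'(0)$ to $g_j(0)$. Near the junctions, let $\varphi_j$ be the pull-back of the germ of $\varphi_1$ at $0$. Define $\varphi_1$ by interpolating its germs.

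Now follow each arc up its tower. Call a step \emph{special} if it is critical or is the step $I'\to G(I')$. After each special step, choose $\varphi$ anew on the arc by interpolating the prescribed germs. After the last special step of a tower, use instead the pull-back of $\varphi_1$. Through all other steps, transport $\varphi$ by $g'$ and $g$. Then $\varphi g'=\psi_0g\varphi$, where $\psi_0$ is supported in the interiors of the arcs following special steps. Near a critical value $\psi_0=\varphi_{j+1}T_j^{-1}$. So $\psi_0$ is smooth, and it is $O(\|g-g'\|_*)$-close to the identity.

Transplant $\psi_0$ to the intervals of $G$ which follow the special steps. These contain or adjoin critical values, so we get one source on each circle. Transplant $\varphi\psi_1\varphi^{-1}$ in the same way, and reorder the factors by conjugation. The resulting chain $\psi G$ has the base orbit and the branch of $G$, and its induced chain is conjugate to $f$ by $\varphi h_1$. Hence it has the signature of $F$. Let $h$ be the conjugacy. By uniqueness, $h$ is $\varphi h_1$ in coordinates on every atom. It is smooth across the base orbit, which $F$ carries diffeomorphically to $c$.
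\end{proof}

With $g'=f$ we call this the \emph{standard link} of the branch; it has $\delta\lesssim\|f-g\|_*$. With $g'=g$ we call it the \emph{lift} of $(h_1,\psi_1)$; no new source appears. The lemma also applies to iterates of $\cR$.

\begin{lem}\label{qs}
Let $F,G\in\bK$ be irrational, with a common branch of level $M$. Let $h$ match the base orbits and be uniformly quasisymmetric on the union of any two adjacent atoms. Then $h$ is uniformly quasisymmetric on intervals of level $n_0$.
\end{lem}
\begin{proof}
Adjacent atoms are comparable by (B1) and (B4), so it suffices to consider points of the base orbit. For two such points $x,y$, let $n$ be the largest level with $y$ between $x$ and $F^{\pm Nq_n}(x)$. If $n>M-2$, only boundedly many atoms separate them. Otherwise let $k$ be the number of steps of $\gamma=F^{\pm Nq_{n+1}}$ from $x$ to $y$. By (B4),
$$|x-y|\asymp\ell_n(x)\sum_{i<k}(1+D_n(\gamma^ix))^{-2}.$$
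The branch determines $k$ and $D_n$ up to a bounded error. So it determines $|x-y|/\ell_n(x)$ and $\ell_{n+1}(x)/\ell_n(x)$ up to bounded factors. If $|x-y|\asymp|x-y'|$, then by (B1) the levels of $y$ and $y'$ differ by $O(1)$. Hence $|hx-hy|\asymp|hx-hy'|$.
\end{proof}

Let $\omega(h,y)$ be the uniform distance on $[-y,y]$ from $h$ to the affine maps, divided by the length of the image. Let $\omega_n(h)$ be the maximum of $\omega(h,A\ell_n(0))$ over the circles. Here $A$ is so large that these neighborhoods contain the domains of the data.

\begin{lem}\label{compare}
Let $F\in\bK$ be irrational, with a branch of level $n\ge n_0$. Let $(h,\psi)$ be a link from $F$ to $G\in\bK$ which matches the base orbits. Assume its sources have at most $\vartheta\lesssim1$ times the scale of level $n$. Assume also that $e$ is small, or that $G$ is irrational and $Q(h)$ is bounded. Then the data of $F$ and $G$ differ by $O(e)$ on their whole domains. For every $\eps>0$, their distance is at most
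$$\eps e+C_\eps(\omega_n(h)+\vartheta\delta).$$
\end{lem}
\begin{proof}
If $e$ is not small, the branch of $G$ has a margin depending only on $Q(h)$. The first claim then follows from Lemma~\ref{koebe}.

Let $e$ be small. The rescaled critical steps clearly differ by $O(e)$. For an iterate as in Lemma~\ref{koebe}, let $T$ be the real diameter of the disc. Let $u_j$ and $\tilde u_j$ be the rescalings of $F^j$ near $T$ and of $G^j$ near $h(T)$. The orbit meets each source boundedly many times, so $G^j(hT)$ and $h(F^jT)$ agree up to a relative error $O(\delta)$. Put $t_j=|F^jT|/\dist(F^jT,0)$. The logarithm of the corresponding ratio for $G$ differs from $\log t_j$ by $O(e(1+|\log t_j|))$. The function $\sin^2(\pi z)SF(z)$ is bounded, holomorphic near $\RR$, and Lipschitz in $F$. So the chain rule gives
$$\|S\tilde u_k-Su_k\|\lesssim\sum_{j<k}t_j^{3/2}\big(e+\|\tilde u_j-u_j\|_{C^1}\big).$$
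The two maps agree within $O(e)$ at three real points, so $\|\tilde u_k-u_k\|_{C^1}\lesssim e+\|S\tilde u_k-Su_k\|$. By (B3) and Gronwall's inequality, $\tilde u_k$ is defined on the disc and is $O(e)$-close to $u_k$.

On the real line $h$ conjugates the data up to $O(\vartheta\delta)$. Their real restrictions therefore differ by $O(\omega_n(h)+\vartheta\delta)$. The two-constants theorem gives the second claim.
\end{proof}

\section{{\it A priori} bounds for links}\label{sec:apriori}
In this section $(h,\psi)$ is a link between chains $F,G\in\bK$, and $F$ is irrational. We assume a bound on $Q(h)$, on which all constants may depend.

\subsection{Harmonic extensions}
Give the upper half-plane its hyperbolic metric, and let $dm=dA/y^2$, where $dA$ is Euclidean area. We use the following facts. The map $h$ has a unique quasiconformal harmonic extension $H$ \cite{Mar}. Its distance from the Beurling--Ahlfors extension is bounded in terms of $Q(h)$ \cite{BH}. The Hopf differential $\Phi=H_z\overline{H_{\bar z}}/(\Im H)^2$ is holomorphic. The map $H$ is uniformly quasiconformal and bi-Lipschitz, and its Beltrami coefficient satisfies $|\mu_H|\asymp y^2|\Phi|$ \cite{Wan}. By uniqueness $H$ descends to the cylinders, and we extend it by symmetry.

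As for any uniformly quasiconformal extension,
\begin{equation}\label{shift}
Q(h)+\dist\big(H(x+iy),\,h(x)+i(h(x+y)-h(x))\big)\lesssim\sup|\mu_H|.
\end{equation}
If $H_0$ is another map, with tension field $\tau$, the Hessian of the distance function gives
\begin{equation}\label{sub}
\Delta u\ge c\tanh(u/2)-|\tau|,\qquad u=\dist(H,H_0).
\end{equation}

\begin{lem}\label{hopf}
We have $\sup y^2|\Phi|\asymp Q(h)$. Consider a sequence of maps $h$, rescaled to fix $0$ and $1$, and numbers $e\gtrsim\sup y^2|\Phi|$. Then $h-\id=o(e)$ if and only if $\Phi=o(e)$, both locally uniformly. In that case $H-\id=o(e)$ as well.
\end{lem}
\begin{proof}
If $\Phi=o(e)$, then $\mu_H/e$ is bounded and tends to $0$ pointwise. So $H-\id=o(e)$, by the Ahlfors--Bers variation formula if $e\to0$, and by compactness otherwise.

If $h-\id=o(e)$, then \eqref{shift} gives $\limsup\dist(H,\id)/e\le C$ on every compact set, with the same $C$. By \eqref{sub} and the maximum principle on large balls, $\dist(H,\id)=o(e)$. Interior estimates give $\Phi=o(e)$.

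Finally, if $Q(h)=o(\sup y^2|\Phi|)$, rescale at a point where the supremum is almost attained. The last paragraph gives a contradiction.
\end{proof}

Let $H_0$ be a smooth extension of $h$ which is holomorphic to infinite order on $\RR$. Its tension is $O(y)$, and $y$ is harmonic. So \eqref{sub}, the maximum principle and interior estimates give
\begin{equation}\label{smooth}
H=H_0+O(y^2),\qquad \mu_H=O(y),
\end{equation}
with constants depending on $h$. In particular, the following energy is finite:
$$\cE(H)=\int\frac{|H_{\bar z}|^2}{(\Im H)^2}\,dA=\int W_H\,dm,\qquad W_H\circ H=\frac{|\mu_H|^2}{1-|\mu_H|^2}.$$
The integrals are taken over the $N$ upper half-cylinders.

\subsection{The energy inequality}
\begin{lem}\label{area}
There is a neighborhood $U$ of $\TT$, containing a strip of definite width, such that for every symmetric $W\ge0$
$$\int_UW\circ G\,dm\le\int W\,dm+C\int_UW\circ G\,dA.$$
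\end{lem}
\begin{proof}
The identity $\sum_{k=0}^{d-1}\sin^{-2}(\theta+k\pi/d)=d^2\sin^{-2}d\theta$ shows that $z^d$ preserves $m$ for odd $d$. A real conformal map $\phi$ satisfies $\phi^*m=(1+O(y^2))m$. Near $0$ write $G=G(0)+\phi^d$. Let $U$ be the union of a thin strip and the $\phi$-preimage of a small round disc. On the rest of the strip $G$ is conformal and injective, and its image misses the image of the disc. Now change variables on the two parts.
\end{proof}

Extend a source of small size $\delta$ and scale $s$ by
$$\Psi(z)=z+\chi(y/s)\sum_{k\le3}(\psi-\id)^{(k)}(x)\,(iy)^k/k!,$$
where $\chi$ is a cutoff. This map is the identity outside a square of side $O(s)$. Near each point it is within $O(\delta y^2/s^2)$ of an isometry in the hyperbolic $C^2$ sense. A source of bounded size is a product of boundedly many small ones. We thus obtain an extension $\Psi$ of $\psi$. Put $H^\flat=\Psi^{-1}H$. The integral of $y^2/s^2$ against $m$ over the square is bounded, so
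\begin{equation}\label{src}
\cE(H^\flat)\le\cE(H)+C\delta e.
\end{equation}

Since $H^\flat$ takes $F(0)$ to $G(0)$, the equation $GH'=H^\flat F$ defines a quasiconformal extension $H'$ of $h$ to a strip $|y|<2y_*$ of definite width. Near $0$ it is obtained by taking a $d$-th root. We have $|\mu_{H'}|=|\mu_{H^\flat}|\circ F\lesssim e$. Also $|H'-\id|\lesssim e$ for $y\asymp y_*$, since there the inverse branches of $G$ are regular. Substituting \eqref{smooth} into the definition shows that $H'$ satisfies \eqref{smooth} too.

Call a sequence of links \emph{concentrated} if $\delta+\|F-G\|+\|h-\id\|_\infty=o(e)$.

\begin{prop}\label{energy}
We have $\int_{0<y<y_*/2}\dist(H,H')^2\,dm\lesssim e^2$. Along a concentrated sequence this integral is $o(e^2)$.
\end{prop}
\begin{proof}
Let $\chi(y)$ be a cutoff supported in $[u,y_*]$ and equal to $1$ on $[2u,y_*/2]$. Put $\hat H=\chi H'+(1-\chi)H$. This is a compactly supported variation of $H$, so $\cE$ changes by a fixed multiple of the change in Dirichlet energy. Convexity of the latter for nonpositively curved targets \cite[\S2.2]{KS} and Hardy's inequality give
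$$\cE(\hat H)-\cE(H)\gtrsim\int|\nabla\dist(H,\hat H)|^2dA\ge\frac14\int\dist(H,\hat H)^2dm.$$

By \eqref{smooth}, the region $y<2u$ contributes $O(u)$ to $\cE(\hat H)$. We have $W_{H'}=W_{H^\flat}\circ G$. So Lemma~\ref{area} and \eqref{src} bound the energy of $H'$ on the strip. Letting $u\to0$, we find that the integral in the statement is at most a constant times
$$\delta e+\int_UW_{H^\flat}\circ G\,dA+\int_{y>y_*/2}|\mu_H|^2dm+\sup_{y_*/2\le y\le y_*}|H-H'|^2.$$
Each term is $O(e^2)$.

Along a concentrated sequence, Lemma~\ref{hopf} gives $\mu_H=o(e)$ pointwise. Together with \eqref{shift}, it also gives $H-\id=o(e)$ uniformly on the strip. By dominated convergence each term is $o(e^2)$.
\end{proof}

\begin{cor}\label{good}
{\rm(a)} For every $\eps>0$, we have $\omega_n(h)\le\eps e$ for all but boundedly many $n$.

{\rm(b)} Along a concentrated sequence, $\sup_y\omega(h,y)=o(e)$.
\end{cor}
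\begin{proof}
Let $B_R$ be a disc of radius $\asymp R$ at distance $R$ from $0$, well inside the sector $0<\arg z<\pi/d$. Consider a sequence of links and scales $R\to0$ with
$$\int_{B_R}\dist(H,H')^2dm=o(e^2).$$
Assume also that near $H(F(B_R))$ the map $\Psi^{-1}$ is $o(e)$-close to an isometry. We claim that $\omega(h,AR)=o(e)$ for every fixed $A$.

Rescale $B_R$ and its images to unit size. The Laplacians of $H$ and $H'$ are $O(e)$, and $\|H-H'\|_{L^2}=o(e)$. So $\|\nabla(H-H')\|_{L^2}=o(e)$ on a smaller disc, and the Hopf differentials of $H$ and $H'$ differ by $o(e)$ in $L^1$. From $GH'=H^\flat F$ we get
$$(\Lambda\circ H')\,\Phi_{H'}=F^*\Phi+o(e),\qquad\Lambda(z)=\frac{(\Im z)^2|G'(z)|^2}{(\Im G(z))^2}.$$
After rescaling, $\Lambda$ tends to $(d\sin\theta/\sin d\theta)^2$, where $\theta=\arg z$. Along a subsequence, $H'$ tends to a homeomorphism, while $\Phi/e$ and $F^*\Phi/e$ tend to holomorphic functions. If these were nonzero, their ratio would be real and nonconstant, which is impossible. So the limit of $\Phi/e$ vanishes on a disc, and hence on the half-plane. Lemma~\ref{hopf} proves the claim.

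For (a), suppose the number of bad levels tends to infinity. The assumption on $\Psi$ holds once $H(F(B_R))$ is far in scale from all the sources. The discs for dyadic $R$ have bounded overlap. So by Proposition~\ref{energy} some bad scale satisfies the hypotheses of the claim, a contradiction. In (b) the claim applies to every sequence $R\to0$, and for the other scales we use $h-\id=o(e)$.
\end{proof}

\subsection{Bounds on all scales}
\begin{prop}\label{sup}
There is $n_*$ with the following property. If $G=F$ and $h$ fixes a base orbit of level $n\ge n_*$, then $Q(h)\lesssim\delta$.
\end{prop}
\begin{proof}
Otherwise there is a sequence with $n\to\infty$ and $\delta=o(Q)$, where $Q=Q(h)$. Since $h$ preserves each atom, $|h-\id|\lesssim Q\ell_{n-1}$. So the sequence is concentrated.

Choose $x,y$ at which at least half the supremum defining $Q$ is attained. Rescale $[x,x+y]$ and its image to $[0,1]$. Along a subsequence, either $Q\to0$ and $(h-\id)/Q$ tends to a Zygmund function $\alpha$, or $h$ tends to a quasisymmetric map $h_\infty$. The limit is not affine, and we shall show that it is.

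Let $\cD_h(\bq)$ be the change under $h$ of the logarithm of the cross-ratio of a quadruple $\bq$. Let $T$ be an interval containing $\bq$. Put $t=|T|/\dist(T,0)$, and let $\tilde t$ be the same ratio for $h(T)$. If both are small, then
\begin{equation}\label{step}
|\cD_h(F\bq)-\cD_h(\bq)|=|\cD_{\psi F}(h\bq)-\cD_F(\bq)|\lesssim Q(t^{3/2}+\tilde t^{3/2}).
\end{equation}
Indeed, the sources contribute $O(\delta\tilde t^2)$. The quantity $\cD_F(\bq)$ is $t^2$ times a Lipschitz function of $t$ and of the shape and position of $\bq$. For small $Q$, the map $h$ changes shape and position by $O(Q)$, and $\log t$ by $O(Q|\log t|)$. For other $Q$ the estimate is trivial. Note also that (B1) and (B3) hold for the $h$-images of intervals, by quasisymmetry.

Fix a quadruple $\bq$ in the rescaled coordinate, and let $T$ be the hull of $\bq\cup\{x\}$. Let $m$ be the largest level such that $T$ lies between $F^{-Nq_m}(x)$ and $F^{Nq_m}(x)$, or $m=-1$ if there is none. Passing to a subsequence, we have three cases.

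\emph{Case 1: $m$ is bounded.} Then $\ell_{n-1}=o(|T|)$ on $T$, and so $\cD_h(\bq)=o(Q)$.

\emph{Case 2: $m\to\infty$, and $T$ is comparable to an interval of level $m$ or $m+1$ and is covered by boundedly many such intervals.} Fix a small $\eta>0$, and iterate $T$ until $t\ge\eta$. By (B2), this happens within boundedly many returns of that level, and with bounded distortion. By \eqref{step} and (B3), the total change of $\cD_h$ is at most $\eps(\eta)Q$, where $\eps(\eta)\to0$ as $\eta\to0$. At the last moment $\cD_h=o(Q)$, by Corollary~\ref{good}(b). Hence $\cD_h(\bq)=o(Q)$.

If one of these two cases holds for every $\bq$, then $\alpha$ is a quadratic polynomial or $h_\infty$ is M\"obius. A Zygmund polynomial is affine, and so is a M\"obius homeomorphism of $\RR$. Otherwise, by (B4), we are in the following case.

\emph{Case 3: $m\to\infty$ and $\ell_{m+1}(x)\ll y\ll\ell_m(x)$.} Let $\gamma$ be the rescaling of $F^{Nq_{m+1}}$, and let $\beta=\max_{[-1,1]}|\gamma-\id|$. By (B4), $y/\ell_m(x)\lesssim\beta\to0$. Moreover $(\gamma-\id)/\beta$ tends to a nonzero polynomial $X$ of degree at most $2$ which does not change sign. The iterates $\gamma^{[s/\beta]}$ tend to the flow of $X$. Up to an affine change and a constant factor, $X$ is $1$, $x^2$ or $1+x^2$.

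Suppose $Q\to0$. By \eqref{step}, (B2) and (B3), one application of $\gamma$ changes $\cD_h$ by $O(Q(y/\ell_m(x))^{4/3})=o(Q\beta)$. So the flow changes the vector field $\alpha$ only by quadratic polynomials. Hence $\alpha'''=c/X^2$ on each interval where $X\ne0$. If $X$ has no zeros, the Zygmund condition at infinity forces $c=0$. If $X=x^2$, continuity at $0$ forces $c=0$ on both sides, so $\alpha$ is an affine function plus $b|x|$. The flow changes $|x|$ by a multiple of $x|x|$, so $b=0$. Thus $\alpha$ is affine.

Suppose $Q\not\to0$. Since $\delta\to0$, we still have $S(\psi F)\le C-c/x^2$. As (B1) and (B3) hold for $\psi F$, so does (B4). Therefore $h_\infty$ conjugates the flow of $X$ to the flow of a polynomial of the same kind. The number of zeros and the finiteness of the time needed to reach infinity are preserved, so the two polynomials have the same normal form. In the coordinate $x$, $-1/x$ or $\arctan x$ respectively, $h_\infty$ is affine on each orbit, with a single slope. Since $h_\infty(\pm\infty)=\pm\infty$, it is affine in $x$.
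\end{proof}

\begin{thm}\label{apriori}
Let $f=\cR_wF$, where $F\in\bK$ is irrational and $w$ has level at least $n_*$. Let $(h_1,\psi_1)$ be a link from $f$ to a chain $g$, with $Q(h_1)$ bounded and with at most two sources on each circle, all deep, of total size $\delta$. Then
$$Q(h_1)\lesssim\|f-g\|_*+\delta.$$
\end{thm}
\begin{proof}
We may assume that the right side is small. Lemma~\ref{surgery}, with $G=F$ and $g'=g$, gives a link $(h,\psi)$ from $F$ to itself. Its sources have size $\lesssim\|f-g\|_*+\delta$, and $h$ fixes the base orbit. On each pair of adjacent atoms $h$ is uniformly quasisymmetric, so $Q(h)$ is bounded. Apply Proposition~\ref{sup}. Finally, $\varphi h_1$ is conjugate to $h$ by the coordinates $\pi_j$, so $Q(h_1)\lesssim Q(h)+\|\varphi-\id\|_{C^2}$.
\end{proof}

\section{Convergence of renormalization}\label{sec:conv}
In this section $(f_k)_{k\ge-1}$ is an orbit, for which weakly admissible branches are allowed. The chains $g_k$ are obtained from $g_0\in\bK$ by the same branches, and $\Delta_k=\|f_k-g_k\|$. We assume one of the following.
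\begin{enumerate}
\item[(i)] The chains $g_{-1},g_0,g_1,g_2$ also form an orbit, with the same branches.
\item[(ii)] The chain $g_0$ is sufficiently close to $f_0$, depending on $f_0$.
\end{enumerate}
All links below have bounded $Q$. In case (ii) they are close to the identity. In case (i), lift them to time $-1$ and apply Lemma~\ref{qs} to the composite branch.

\begin{lem}\label{top}
There is $C$ such that the following holds for all large $L$. Let $(h,\psi)$ be a link from $f_0$ to $g_0$ with bounded $Q(h)$, matching the base orbits of $w_0$. Suppose it has at most two sources on each circle, of level at least $L$. Then $\Delta_1\le\Delta_0/20+C\delta$.
\end{lem}
\begin{proof}
By Theorem~\ref{apriori}, $e\lesssim\Delta_0+\delta$. Fix $\eps>0$. By Corollary~\ref{good}(a), there is an even level $n\ge n_*$, bounded in terms of $\eps$, at which $\omega_n(h)/e$ is as small as we wish. Choose an admissible branch of level $n$ for $f_0$. If $L$ is large, its base orbit avoids the sources, so $g_0$ has the same branch. By Lemma~\ref{compare}, the data of level $n$ differ by at most $\eps e$.

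So the renormalizations of level $n$, and their coordinates, differ by $O(\eps e)$. Read in these coordinates, $h$ is a link $h'$ between the renormalizations. Theorem~\ref{apriori} gives $Q(h')\lesssim\eps e+\delta$. Hence $\omega_L(h)\lesssim\eps e+\delta$. Lemma~\ref{compare} at level $L$ now gives
$$\Delta_1\le\eps'e+C_{\eps'}(\eps e+\delta).$$
Choose $\eps'$ small, and then $\eps$.
\end{proof}

\begin{thm}\label{three}
If $L$ is large, then $\Delta_1\le\frac1{10}(\Delta_0+\Delta_2)$.
\end{thm}
\begin{proof}
The standard link of $w_1$, from $f_1$ to $g_1$, has $\delta\lesssim\Delta_2$. By Theorem~\ref{apriori} it has $e\lesssim\Delta_1+\Delta_2$. As in the last proof, for large $L$ there is a branch of a level $n\ge n_*$, bounded in terms of $\eps$, whose data for $f_1$ and $g_1$ differ by at most $\eps e$. The standard link of this branch has $\delta\lesssim\eps e$. Lift it to time $0$. Lemma~\ref{top} gives $\Delta_1\le\Delta_0/20+C\eps(\Delta_1+\Delta_2)$. Take $\eps$ small.
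\end{proof}

We now fix $L$. If a nonnegative sequence satisfies $\Delta_k\le\frac1{10}(\Delta_{k-1}+\Delta_{k+1})$ for $0<k<M$, the discrete maximum principle gives
\begin{equation}\label{exp}
\Delta_k\le2^{-k}\Delta_0+2^{k-M}\Delta_M.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{A}(2)]
The set $\bK$ is bounded. So by \eqref{exp}, two forward orbits with the same signatures and branches are $O(2^{-k})$-close at time $k$. This gives uniqueness. For existence, realize the signature at time $-j$ by Lemma~\ref{model} and renormalize. As $j\to\infty$, these orbits form a Cauchy sequence at each time. The limit is a complete orbit with the required signatures. The last assertion follows from Lemma~\ref{comb}(c).
\end{proof}

\section{Hyperbolicity}
Differentiating Theorem~\ref{three} in case (ii), we see that the norms $\|v_k\|$ of an orbit of $D\cR$ satisfy \eqref{exp}. Let $E^s$ consist of the vectors with bounded forward orbit. Along a complete orbit, let $E^u$ consist of the vectors which have a bounded backward orbit. By \eqref{exp}, these spaces are closed and invariant, they satisfy the inequalities of Theorem~\ref{A}(3), and $E^s\cap E^u=0$. It remains to count dimensions and to bound the projections.

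\begin{lem}\label{cone}
Let $g\ne g'$ tend to $f_0$, with $\sigma(g)=\sigma(g')$ irrational and $(g-g')/\|g-g'\|\to v$. Then $v\in E^s$.
\end{lem}
\begin{proof}
For any fixed $M$, the first $M$ branches of $f_0$ are eventually admissible for $g$ and $g'$. Continue with any admissible branches. By \eqref{exp}, the distance at time $k\ge1$ is at most $2^{1-k}\|\cR g-\cR g'\|$. This is at most $C(f_0)\|g-g'\|$. So the orbit of $v$ is bounded.
\end{proof}

\begin{prop}\label{dim}
Along a complete orbit, $\operatorname{codim}E^s\le N\le\dim E^u$.
\end{prop}
\begin{proof}
Let $\mathbf 1$ be the constant vector field. Let $V$ be a finite-dimensional space with $V\cap(E^s+\RR\mathbf 1)=0$. The rotation number is monotone, and strictly so at irrational values. So for small $u\in V$ there is a unique $c(u)$ such that $f_0+u+c(u)\mathbf 1$ has the rotation number of $f_0$. Moreover $|c(u)-c(u')|\le\|u-u'\|$. No limit of secants of this graph lies in $E^s$. By Lemma~\ref{cone}, the angles $(\tau_1,\dots,\tau_{N-1})$ define a continuous injection of a neighborhood of $0$ in $V$. Hence $\dim V\le N-1$, and $\operatorname{codim}E^s\le N$. In particular, $E^u$ is finite-dimensional.

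Let $\sigma'$ be an irrational signature close to $\sigma(f_0)$. Pull it back by the branches $w_{-1},w_{-2},\dots$. We claim that they all remain weakly admissible. For $w_{-1}$ this follows from continuity. For $k\ge2$, use the atoms of the composite branch from time $-k$ to time $0$. The relevant angular distances span many of these atoms, and the angular length of each atom changes by a factor close to $1$. This proves the claim.

As in \S\ref{sec:conv}, we get a unique backward orbit $g_k(\sigma')$, $k\le0$, with these signatures. It lies in the compact set $\bK(2r,C/2)$, so it is continuous in $\sigma'$. By \eqref{exp},
$$\|g_k(\sigma')-g_k(\sigma'')\|\le2^{k}\|g_0(\sigma')-g_0(\sigma'')\|,\qquad k\le0.$$
Let $\sigma'\ne\sigma''$ tend to $\sigma(f_0)$, and divide these differences by their norm at time $0$. Since $\cR$ is compact, a subsequence converges at each time. The limit is a bounded backward orbit of $D\cR$ ending in a unit vector.

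So if $P$ is a projection onto $E^u$, the map $\sigma'\mapsto Pg_0(\sigma')$ is injective near $\sigma(f_0)$. Fixing the rotation number, we find uncountably many disjoint embedded $(N-1)$-balls in $E^u$. By invariance of domain, $\dim E^u\ge N$.
\end{proof}

Thus the tangent space is $E^s\oplus E^u$. The next statement bounds the projections, even in the weak norm $\|\cdot\|_*$, and completes the proof of Theorem~\ref{A}.

\begin{prop}\label{weak}
Let $(f_k)_{k\ge-2}$ be an orbit. At $f_0$, let $v=s+u$, where $s\in E^s$ and $u=D\cR u'$ with $\|u'\|\le\|u\|$. Then $\|u\|\lesssim\|v\|_*$. Moreover, for each $\eps>0$ and all small $t$, there is a link from $f_0$ to $f_0+ts$ with $\delta\le\eps|t|$ and $Q(h)\lesssim|t|(\|v\|_*+\eps)$.
\end{prop}
\begin{proof}
The standard link for $\cR^M$ has $\delta\lesssim2^{-M}|t|\,\|s\|$, which is at most $\eps|t|$ for large $M$. Put $g=f_{-1}-tu'$. Then $f_0+ts-\cR g=tv+o(t)$. By Lemma~\ref{surgery} we get a link from $f_{-1}$ to $g$ with $\delta\lesssim|t|(\|v\|_*+\eps)$. Lemma~\ref{top} gives $\|u\|\le\|u'\|/20+C(\|v\|_*+\eps)$. This proves the first claim. The second follows from Theorem~\ref{apriori}.
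\end{proof}

\section{Constructing the invariant manifolds}\label{sec:mfld}
From now on constants may depend on $L$. The operators $\cR_w$ are not uniformly analytic, but their graphs are. For a complete orbit, let $\mathcal T$ be the complex space of pairs $(v,D\cR v)$ at $(f_0,f_1)$, with the maximum norm.

\begin{thm}\label{graph}
There is a real-symmetric holomorphic map $\Theta$ from a ball of uniform radius in $\mathcal T$ to $\bB\times\bB$ such that, uniformly,
$$\Theta(t)=(f_0,f_1)+t+O(\|t\|^2).$$
For real $t$ we have $\Theta(t)=(g,\cR_{w_0}g)$, where $g$ has the branch $w_0$. Conversely, suppose $g$ has this branch and the standard link from $f_0$ to $g$ has sufficiently small $e$. Then $(g,\cR_{w_0}g)=\Theta(t)$ with $\|t\|\lesssim e$.
\end{thm}

\subsection{Passing through a gate}
Let $\gamma_j\to\gamma_\infty$ be real-symmetric holomorphic maps near a real point $p$. Suppose $\gamma_\infty(p)=p$, $\gamma_\infty'(p)=1$ and $\gamma_\infty''(p)\ne0$, and that $\gamma_j$ has no real fixed points near $p$. The real point $p_j\to p$ with $\gamma_j'(p_j)=1$ is a \emph{gate}. Fix $x^-$ near $p$ on the incoming side. Let $x_j^+=\gamma_j^{k_j}(x^-)$ lie at a definite small distance on the outgoing side.

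\begin{lem}\label{gate}
For large $j$ there are uniformly bounded real-symmetric holomorphic functions $c_j(\gamma,\xi)$, defined on balls of fixed radius about $(\gamma_j,0)$ and vanishing at the center, with the following properties.
\begin{enumerate}
\item The map $(\gamma+c_j)^{k_j}$ takes $x^-$ to $x_j^++\xi$. It is bounded and holomorphic in $(\gamma,\xi,z)$, for $z$ in a fixed neighborhood of a fundamental interval at $x^-$.
\item At the center, $dc_j(\dot\gamma,\dot\xi)=-\dot\gamma(p_j)+o(\|\dot\gamma\|+|\dot\xi|)$.
\item If $(\gamma,\xi)$ is a real point of the ball and $\gamma^{k_j}(x^-)=x_j^++\xi$, then $c_j(\gamma,\xi)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
We use perturbed Fatou coordinates \cite{Sh}. Suppose a map near $\gamma_\infty$ has a fixed point near $p$ with multiplier $e^{2\pi i\alpha}$, where $|\arg\alpha|<\pi/4$. Then it has univalent coordinates $\mathcal F^\mp$ on fixed incoming and outgoing regions. They depend holomorphically on the map and tend to those of $\gamma_\infty$. The passage in $k$ steps is $(\mathcal F^+)^{-1}(\mathcal F^-+k-1/\alpha)$.

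This applies to $\gamma_j$, with some $\alpha_j\to0$ such that $k_j-1/\alpha_j$ is bounded. For small $\theta$, put $1/\alpha=1/\alpha_j+\theta$. Solve $\gamma'(z)=e^{2\pi i\alpha}$ for $z$ near $p$, and set $c=z-\gamma(z)$. Then $c$ and the passage map of $\gamma+c$ are bounded holomorphic functions of $(\gamma,\theta)$. At the center $dc=-\dot\gamma(z)+(1-e^{2\pi i\alpha_j})\,dz$, which gives (2).

At $\gamma=\gamma_j$ the Fatou coordinates converge to limits independent of $\theta$. So the $\theta$-derivative of the image of $x^-$ is bounded away from $0$, and we may replace $\theta$ by $\xi$. This gives (1). The function $c_j$ is real-symmetric because the solution is locally unique. A map $\gamma$ as in (3) has no real fixed point near $p$, so its $\alpha$ lies in the sector. The formula for the passage then forces $\theta$ to be small, and (3) follows.
\end{proof}

\subsection{Proof of Theorem~\ref{graph}}
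It suffices to find uniform bounds along a subsequence of an arbitrary sequence of complete orbits. We drop the index, write $f=f_0$, and pass to subsequences freely. The words ``bounded'' and ``definite'' refer to the sequence.

Put $\ell_{-1}=1$. By (B1), $\ell_n(0)$ is definite for $n\le L$. An \emph{$n$-transition} is a germ of $f^k$ at a point $x$ such that $k/q_n$ is bounded and $\ell_{n-1}$ is definite at both $x$ and $f^k(x)$. By (B2) it has bounded derivative.

For $n=0,\dots,L$ we construct real-symmetric complex submanifolds $\Gamma_n\subset\bB\times\CC^{m_n}$ through $(f,0)$ with four properties.
\begin{enumerate}
\item[(a)] $\Gamma_n$ is a bounded holomorphic graph over a definite ball in its tangent space.
\item[(b)] The coordinates in $\CC^{m_n}$, called \emph{phases}, are the displacements of the images of boundedly many points under transitions of order at most $n$.
\item[(c)] Every $n$-transition extends to a bounded holomorphic function on the product of a definite neighborhood of $(f,0)$ in $\Gamma_n$ and a definite disc. At real points of $\Gamma_n$ it is the iterate of the corresponding chain.
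\item[(d)] $\Gamma_n$ contains every real chain near $f$ whose phases are small.
\end{enumerate}
For $\Gamma_0$ take a ball in $\bB$. Suppose $\Gamma_n$ has been constructed, and put $\gamma=f^{Nq_n}$.

\emph{Step 1: reduction to gates.} Write an $(n+1)$-transition as $f^{k'}\circ\gamma^i$ with $k'<Nq_n$. The $\gamma$-orbit of $x$ crosses boundedly many intervals of level $n-1$. So $f^{k'}$ and each factor $\gamma$ are $n$-transitions. By (B2), the displacement $\ell_n$ of $\gamma$ is definite at both ends of this orbit.

Where the displacement is small, $\gamma$ is conjugate by a coordinate $\pi_j$ to a return map of $f_{-1}$ of level $L+n$. By (B4), the limit of $\gamma$ has only nondegenerate parabolic fixed points. Hence $\gamma^i$ is a composition of boundedly many single steps and passages through gates.

Let $J$ be the interval of level $n-1$ at the critical point of the first circle (the whole circle if $n=0$). Let $p_1,\dots,p_m$ be the gates in $J$. Every gate above is carried to some $p_i$ by a univalent $n$-transition commuting with $\gamma$, namely its first entry map. So only the passages through $p_1,\dots,p_m$ need to be controlled. Let $c_i$ be the function given by Lemma~\ref{gate} at $p_i$, and set
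$$\Gamma_{n+1}=\{(\zeta,\xi)\in\Gamma_n\times\CC^m:\ c_i(\gamma_\zeta,\xi_i)=0,\ 1\le i\le m\}.$$
Here $\gamma_\zeta$ is the extension of $\gamma$ given by (c). Properties (b), (c) and (d) follow from Lemma~\ref{gate}. Property (a) follows from the implicit function theorem once the differential of $(c_1,\dots,c_m)$ has a bounded right inverse.

\emph{Step 2: the gates can be opened independently.} By Lemma~\ref{gate}(2), we need vectors $u_i$, bounded as tangent vectors to $\Gamma_n$, along which the variation of $\gamma$ at $p_k$ is $\delta_{ik}+o(1)$.

Let $b_i$ be a smooth bump function of definite width, supported in $J$, equal to $1$ at $p_i$ and to $0$ at the other gates. Perturb $f$ in the direction $f'b_i$. The orbit of $p_k$ does not visit $J$ again before time $Nq_n$. So the variation of $\gamma$ at $p_k$ is $\delta_{ik}$. A transition of order at most $n$ visits $J$ boundedly many times, so by (B2) its variation is bounded.

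Approximate $f'b_i$ in the norm $\|\cdot\|_*$ by a trigonometric polynomial $v_i$ tangent to $\bB$. Take the approximation so close, depending on $f$, that these variations change by $o(1)$. The norm of $v_i$ in $\bB$ may be huge, but $\|v_i\|_*$ is bounded. Write $v_i=s_i+u_i$ with $s_i\in E^s$ and $u_i\in E^u$. By Proposition~\ref{weak}, $\|u_i\|$ is bounded. Moreover $f$ is linked to $f+ts_i$, with $Q(h)\lesssim|t|$ and with $\delta/|t|$ as small as we wish.

Since $|h-\id|\lesssim|t|$, every transition has bounded variation along $s_i$. At a gate we have $\gamma'(p_k)=1$, and the gap $\kappa=|\gamma(p_k)-p_k|$ tends to $0$. The map $h$ changes this gap by $O(|t|\,\kappa|\log\kappa|)$. So the variation of $\gamma$ at $p_k$ along $s_i$ is $o(1)$. Subtracting, we see that $u_i$ has bounded phase variations and the required effect on the gates. This completes the induction.

\emph{Step 3: the domain of the data.} The data of $w_0$ are $L$-transitions. The endpoints of the intervals forming the $M_j$ are obtained from $c$ by inverting univalent $L$-transitions. So the data are bounded and holomorphic on $\Gamma_L$, though at first only on thin neighborhoods whose size depends on $L$.

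Let $\zeta\in\Gamma_L$ be real and small. By continuity its chain $g$ has the branch $w_0$. Using coordinates built on the thin neighborhoods, we get a standard link from $f$ to $g$ with $\delta\lesssim|\zeta|$. It is continuous in $\zeta$. Along a path from $0$, Theorem~\ref{apriori} keeps $Q(h)\lesssim|\zeta|$. By Lemma~\ref{compare}, the data of $g$ are bounded on the full $3c'$-neighborhoods.

Now expand the data in Taylor series about real points. Each coefficient satisfies the Cauchy bound for the thin neighborhood at complex $\zeta$, and for radius $3c'$ at real $\zeta$. Apply the two-constants theorem on complex lines through real points. It follows that the data are bounded and holomorphic on the $2c'$-neighborhoods, for $\zeta$ in a smaller definite complex ball. Hence $\cR_{w_0}$ continues to a bounded holomorphic map $\Gamma_L\to\bB$.

\emph{Step 4: the norm.} If $g$ has the branch $w_0$, its phases are $O(e)$, where $e$ refers to the standard link. Indeed, $h$ conjugates transitions up to $O(\delta)$. For $g=f+tv$, Theorem~\ref{apriori} gives $e\lesssim|t|(\|v\|+\|D\cR v\|)$. With the Cauchy estimate, this shows that the norm on the tangent space of $\Gamma_L$ is equivalent to that of $\mathcal T$. Let $\Theta$ be the graph parametrization of $\Gamma_L$ followed by $g\mapsto(g,\cR_{w_0}g)$. The converse statement follows from (d). \qed

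\subsection{Proof of Theorem~\ref{B}}
Let $\Theta_k=(\Theta_k',\Theta_k'')$ be the map of Theorem~\ref{graph} at time $k$. Let $\Pi^s,\Pi^u$ be the projections of the splitting. Given $s\in E^s$, we seek a small bounded sequence $(t_k)_{k\ge0}$ with
$$\Theta_k''(t_k)=\Theta_{k+1}'(t_{k+1}),\qquad\Pi^s(\Theta_0'(t_0)-f_0)=s.$$
These equations are holomorphic and uniformly bounded on a uniform ball in $\ell^\infty$. Their linearization is $v_{k+1}-D\cR v_k=z_{k+1}$, $\Pi^sv_0=s$. It has the unique bounded solution
$$v_k=D\cR^ks+\sum_{1\le j\le k}D\cR^{k-j}\Pi^sz_j-\sum_{j>k}D\cR^{k-j}\Pi^uz_j.$$
Both $v_k$ and $D\cR v_k=v_{k+1}-z_{k+1}$ are $O(\|s\|+\sup\|z_j\|)$. So the implicit function theorem gives a unique small solution, holomorphic in $s$ on a ball of uniform radius. The points $\Theta_0'(t_0)$ form $W^s(f_0)$. Its real points share all the branches of $f_0$, and hence its signature.

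The same argument for $k\le0$, with the $E^u$-component prescribed at time $0$, gives $W^u(f_0)$. Working in weighted sequence spaces shows that the corresponding orbits approach $(f_k)$ exponentially. \qed

\subsection{Proof of Theorem~\ref{C}}
Fix a sequence of admissible branches for $f$, the first of which takes a neighborhood of $f$ into $\bK$. Let $g_k$ be the resulting orbit, and $(f_k)$ the complete orbit which it approaches.

Let $\tilde f$ be near $f$, with the same signature. By Theorem~\ref{A}(2), its orbit $\tilde g_k$ is $O(2^{-k})$-close to $f_k$. By Lemma~\ref{qs} and Theorem~\ref{apriori}, the standard links from $f_k$ to $\tilde g_k$ have $e\lesssim2^{-k}$. So for $k\ge k_0$, with $k_0$ uniform, $(\tilde g_k,\tilde g_{k+1})$ is the image of a small vector under $\Theta_k$. By uniqueness, $\tilde g_k\in W^s(f_k)$. Conversely, $\tilde g_k\in W^s(f_k)$ implies that $\tilde f$ has the signature of $f$, since the maps $S_w$ are injective. Thus, near $f$, the class of $f$ is the preimage of $W^s(f_k)$ under an analytic operator. It remains to prove transversality for some $k\ge k_0$.

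The linearized equations above remain invertible along $(g_k)_{k\ge k_0}$. So the tangent space to $W^s(f_k)$ at $g_k$ is $E^s(g_k)$, and it has codimension $N$. Take a complement at time $k_0$ and push it forward. By Theorem~\ref{three} it is eventually expanded at every step. For such $k$, Proposition~\ref{weak} shows that the quotient map by $E^s(g_k)$ is continuous in the norm $\|\cdot\|_*$. By Lemma~\ref{cone}, this map annihilates the fields $\beta\circ g_k-g_k'\beta$, where $\beta$ is a trigonometric polynomial with $\beta(0)=0$.

Let $z$ be any tangent vector at $g_k$. The construction of Lemma~\ref{surgery} gives a smooth family $\psi_tf$ whose induced chain is smoothly conjugate to $g_k+tz$. Approximate its derivative at $t=0$, in a high $C^r$ norm, by an analytic tangent vector $v$ at $f$. The induced chain involves only finitely many iterates, and a change of coordinates adds a coboundary. So the image of $v$ equals $z$ plus a smooth coboundary, up to an error which is arbitrarily small in $\|\cdot\|_*$. Approximate that coboundary by a trigonometric one. We conclude that the derivative of the operator has dense range in the $N$-dimensional quotient, and hence is onto it. \qed

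\begin{thebibliography}{EdFG}
\bibitem[BH]{BH} Y.~Benoist and D.~Hulin, \emph{Harmonic quasi-isometric maps between rank one symmetric spaces}, Ann. of Math. 185 (2017), 895--917.
\bibitem[DMM]{DMM} F.~Diaf, V.~Markovi\'c and A.~Mesbah, \emph{Harmonic extension of Weil--Petersson circle homeomorphisms}, arXiv:2606.11141.
\bibitem[EdF]{EdF} G.~Estevez and E.~de~Faria, \emph{Real bounds and quasisymmetric rigidity of multicritical circle maps}, Trans. Amer. Math. Soc. 370 (2018), 5583--5616.
\bibitem[EdFG]{EdFG} G.~Estevez, E.~de~Faria and P.~Guarino, \emph{Beau bounds for multicritical circle maps}, Indag. Math. 29 (2018), 842--859.
\bibitem[ESY]{ESY} G.~Estevez, D.~Smania and M.~Yampolsky, \emph{Complex a priori bounds for multicritical circle maps with bounded type rotation number}, arXiv:2005.02377.
\bibitem[EY]{EY} G.~Estevez and M.~Yampolsky, \emph{Hyperbolicity of renormalization for bi-cubic circle maps with bounded combinatorics}, arXiv:2112.05849.
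\bibitem[dFdM]{dFdM} E.~de~Faria and W.~de~Melo, \emph{Rigidity of critical circle mappings II}, J. Amer. Math. Soc. 13 (2000), 343--370.
\bibitem[GoY]{GoY} N.~Goncharuk and M.~Yampolsky, \emph{Analytic linearization of conformal maps of the annulus}, Adv. Math. 409 (2022).
\bibitem[GY]{GY} I.~Gorbovickis and M.~Yampolsky, \emph{Rigidity of analytic and smooth bi-cubic multicritical circle maps with bounded type rotation numbers}, Adv. Math. 481 (2025), 110541.
\bibitem[KS]{KS} N.~Korevaar and R.~Schoen, \emph{Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. 1 (1993), 561--659.
\bibitem[Mar]{Mar} V.~Markovic, \emph{Harmonic maps and the Schoen conjecture}, J. Amer. Math. Soc. 30 (2017), 799--817.
\bibitem[McM]{McM} C.~McMullen, \emph{Renormalization and 3-manifolds which fiber over the circle}, Ann. of Math. Studies 142, Princeton, 1996.
\bibitem[Sh]{Sh} M.~Shishikura, \emph{Bifurcation of parabolic fixed points}, in: The Mandelbrot set, theme and variations, London Math. Soc. Lecture Note Ser. 274 (2000), 325--363.
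\bibitem[Wan]{Wan} T.~Wan, \emph{Constant mean curvature surface, harmonic maps, and universal Teichm\"uller space}, J. Differential Geom. 35 (1992), 643--657.
\bibitem[Ya1]{Ya1} M.~Yampolsky, \emph{Hyperbolicity of renormalization of critical circle maps}, Publ. Math. IH\'ES 96 (2002), 1--41.
\bibitem[Ya2]{Ya2} M.~Yampolsky, \emph{Renormalization horseshoe for critical circle maps}, Comm. Math. Phys. 240 (2003), 75--96.
\bibitem[Ya3]{Ya3} M.~Yampolsky, \emph{Renormalization of bi-cubic circle maps}, arXiv:1909.01451.
\bibitem[Yoc]{Yoc} J.-C.~Yoccoz, \emph{Il n'y a pas de contre-exemple de Denjoy analytique}, C. R. Acad. Sci. Paris 298 (1984), 141--144.
\end{thebibliography}
\end{document}
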